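\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}
\def\R{\mathbb{R}}\def\E{\mathbb{E}}
\def\cM{\mathcal{M}}\def\cA{\mathcal{A}}\def\cP{\mathcal{P}}
\def\cD{\mathcal{D}}\def\cL{\mathcal{L}}\def\cT{\mathcal{T}}
\def\bX{\mathbf{X}}\def\bS{\mathbf{S}}
\def\tr{\operatorname{tr}}\def\dist{\operatorname{dist}}
\def\eps{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the Global Doubly Logarithmic Complexity of Semidefinite Programming with Multiple Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
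\maketitle

\begin{abstract}
Superlinear convergence theorems for semidefinite programming (SDP) are asymptotic. Their constants depend on an error bound modulus, which can be doubly exponential in the problem size even when strict complementarity holds with a wide margin. We prove global bounds from which this modulus is absent. If a linear or convex quadratic SDP problem has a strictly complementary solution with relative eigenvalue margin $1/\kappa$, then a predictor-corrector method reaches accuracy $\eps$ in a number of Newton steps that is polynomial in the dimension and linear in $\log\kappa+\log\log(1/\eps)$. The bound has no other dependence on the data. The solution sets may be unbounded, and neither Slater's condition nor nondegeneracy is needed. When $q$ arbitrary linear inequalities are added and only the semidefinite part is strictly complementary, we obtain a bound with the factor $(\log\log(1/\eps))^{O(\log q)}$ and with no condition number for the polyhedral part. As a consequence, optimal values can be compared exactly in polynomially, respectively quasi-polynomially, many arithmetic operations. In the first case this comparison problem is polynomial-time equivalent to PosSLP.
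\end{abstract}

\noindent{\bf Keywords.} Semidefinite programming, superlinear convergence, strict complementarity, multiple solutions, arithmetic complexity

\medskip
\noindent{\bf AMS subject classifications:} 90C22, 90C51, 90C60, 65K05

\section{Introduction}

Fix a block structure, and let $\E$ be the space of real symmetric block diagonal matrices with that structure. Its elements have order $\nu$, and $N=\dim\E$. We consider the convex quadratic semidefinite programming (SDP) problem
\begin{equation}\label{P}
\min\Big\{f(X):=\tfrac12\ip{X}{\cP X}+\ip CX\;\Big|\;\cA X=b,\ X\in\E,\ X\succeq0\Big\},
\end{equation}
where $\cP:\E\to\E$ is self-adjoint and positive semidefinite and $\cA:\E\to\R^m$ is linear. We write $\E=\E_1\times\R^q$, where the last $q$ blocks are scalars that hold the slacks of linear inequalities. Linear, least squares and doubly nonnegative SDP problems all have this form. A Karush-Kuhn-Tucker (KKT) pair is an element of
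\begin{equation}\label{Mdef}
\cM_0:=\{(X,\ \cP X+C-\cA^*y)\mid \cA X=b,\ y\in\R^m\}
\end{equation}
whose components $X,S$ satisfy $X,S\succeq0$ and $\ip XS=0$.

Newton-based implementations of the augmented Lagrangian method (ALM) \cite{ZST,YST} solve many such problems to high accuracy, including problems with multiple solutions. Cui, Sun and Toh \cite{CST} explained this by proving asymptotic superlinear convergence of the outer iterations under \emph{partial strict complementarity}: some KKT pair is strictly complementary in the semidefinite part, and nothing is required of the polyhedral part. Strict complementarity also gives local linear convergence of splitting methods \cite{KJY,DLY} and superlinear convergence of interior point methods \cite{LSZ}. Very recently, superlinear convergence without strict complementarity was obtained in \cite{MST} under a regularity condition on the predictor. The refinement scheme of \cite{MAST} needs only $O(\log\log(1/\eps))$ rounds, but each round solves a new SDP problem.

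These results do not bound the total work by a doubly logarithmic function with controlled constants. A local rate takes effect below a threshold that depends on the instance. For the ALM, the penalty that gives a fast rate depends on an unknown modulus of metric subregularity, a difficulty noted in \cite[Remark 4.1]{CST}. In Example \ref{ex} below, the data are small integers and strict complementarity holds with a wide margin, yet the modulus is doubly exponential in the dimension. Algebraic algorithms \cite{Ren,PK} avoid such moduli, but their cost is exponential in the dimension. For linear programming much more is known. There are iteration bounds that are independent of $b$ and $C$ \cite{VY}, or doubly logarithmic in the accuracy \cite{MT}, and a strongly polynomial algorithm has just been announced \cite{OAI}. We know of no comparable result for SDP.

In this paper we prove global doubly logarithmic bounds under the partial strict complementarity hypothesis of \cite{CST}. We quantify it by numbers $R>0$ and $\kappa\ge1$ such that some KKT pair $(\bar X,\bar S)$, with $\E_1$-parts $(\bar X_1,\bar S_1)$, satisfies
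\begin{equation}\label{SC}
\tr(\bar X+\bar S)\le R,\qquad \bar X_1+\bar S_1\succeq (R/\kappa)I.
\end{equation}
For $\eps\in(0,1)$, an \emph{$\eps$-solution} is a pair $(X,S)\in\cM_0$ with $X,S\succeq-\eps RI$ and $\ip XS\le\eps R^2$. Put $L:=2+\log_2\log_2(2\nu/\eps)$. We show that an $\eps$-solution can be computed by solving
\[
O\big(N\sqrt\nu\,\log(2\nu\kappa)+NL\big)\quad\text{if }q=0,
\qquad
N\sqrt\nu\,\log(2\nu\kappa)\,L^{O(\log 2q)}\quad\text{if }q\ge1
\]
linear systems (Theorems \ref{thm:sc} and \ref{thm:main}). The implied constants are absolute. In particular, no error bound modulus, Hoffman constant or Slater margin appears. Scalar blocks that are strictly complementary with a good margin can be counted in $\E_1$. Since doubly exponential accuracy becomes affordable, we also obtain exact algorithms (Corollary \ref{cor:exact}).

The first bound rests on the fact that the central path can bend only near $2N+2$ values of its parameter, wherever the data may place them. This is a semidefinite counterpart of the picture in \cite{VY,MT} and of the polarized paths of \cite{ADLNV}. The new difficulty is that the range of the solution is an unknown subspace, and not one of finitely many coordinate subspaces. For the second bound we replace each inequality by a quadratic penalty with its own parameter, and we search for these parameters by a recursion in the spirit of \cite{Parys}.

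Section 2 collects estimates for Newton steps and an embedding that supplies a starting point. Section 3 bounds the curvature of the central path and proves the first bound. Section 4 treats linear inequalities and exact computation. Section 5 discusses what remains open. We use the following notation.
\begin{itemize}
\item $\|\cdot\|$ is the Frobenius or Euclidean norm, and $\|\cdot\|_2$ is the spectral norm.
\item A pair $(X,S)$ is \emph{positive} if $X,S\succ0$. Its \emph{gap} is $\ip XS$ and its \emph{trace} is $\tr(X+S)$.
\item Arithmetic operations are exact and consist of $+,-,\times,/$ and comparisons.
\end{itemize}

\section{Preliminaries}

\begin{defn}
An affine set $\cM\subseteq\E\times\E$ is \emph{monotone} if $\dim\cM=\dim\E$ and $\ip{X-X'}{S-S'}\ge0$ for all $(X,S),(X',S')\in\cM$.
\end{defn}

The set $\cM_0$ is monotone whenever it is non-empty. Two elements of a monotone set, with difference $(A,B)$, satisfy
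\begin{gather}
\ip X{S'}+\ip{X'}S\le\ip XS+\ip{X'}{S'},\label{cross}\\
\max\{\|A\|,\|B\|,\|A-B\|\}\le\|A+B\|.\label{minty}
\end{gather}
Hence $\cM$ has exactly one element with any prescribed sum $X+S$ \cite{Minty}. Computing such an element is what we count as one linear system.

If $\cM$ contains a positive pair, then for each $\mu>0$ it contains a unique positive pair $(X_\mu,S_\mu)$ with $X_\mu S_\mu=\mu I$ \cite{KSH}. These pairs form the central path. Since $S_\mu=\mu X_\mu^{-1}$, all $X',S'\succeq0$ satisfy
\begin{equation}\label{dom}
\ip{X_\mu}{S'}+\ip{X'}{S_\mu}\le a\mu\quad\Longrightarrow\quad X'\preceq aX_\mu,\quad S'\preceq aS_\mu .
\end{equation}

For $X\succ0$ and $\mu>0$, define the monotone set
\[
\cM[X,\mu]:=\{(X^{-1/2}UX^{-1/2},\ X^{1/2}VX^{1/2}/\mu)\mid(U,V)\in\cM\}.
\]
The square roots need not be computed. If a scaled matrix $A$ is stored as $X^{1/2}AX^{1/2}$, then all the computations below are rational, with norms compared through their squares.

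For $t\in[0,1]$, let $(U_t,V_t)$ be the element of $\cM[X,\mu]$ with sum $(1+t)I$. It is affine in $t$, and $U_t$ commutes with $V_t$. Set
\[
\delta(X,\mu):=\|U_1-I\|,\qquad\omega(X,\mu):=\|U_0V_0\|,\qquad\bar\omega(\mu):=\omega(X_\mu,\mu).
\]
Here $\delta$ measures the distance to the central path and $\bar\omega$ measures its curvature. The \emph{Newton step with parameter} $t\in(0,1]$ is
\[
X^+:=X^{1/2}U_tX^{1/2},\qquad S^+:=\mu X^{-1/2}V_tX^{-1/2},\qquad\mu^+:=t\mu .
\]
Note that $(X^+,S^+)\in\cM$.

\begin{lemma}\label{lem:newton}
Write $\delta=\delta(X,\mu)$, $\omega=\omega(X,\mu)$ and $\beta_t=\|U_tV_t/t-I\|$.\\[3pt]
(a) $\beta_t\le(1-t)^2\omega/t+(1-t)(1+2\sqrt\omega)\delta+\delta^2$.\\[3pt]
(b) If $\beta_t<1$, then $(X^+,S^+)$ is positive, the eigenvalues of $X^+S^+/\mu^+$ lie in $[1-\beta_t,1+\beta_t]$, and $\delta(X^+,\mu^+)\le\beta_t$.\\[3pt]
(c) If $\delta\le1/32$, then $\omega\le\nu$. If also $\bar\omega(\mu)\le1$, then $\omega\le\bar\omega(\mu)+200\delta$.
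\end{lemma}

\begin{proof}
(a) Let $\Delta=U_1-I$ and $Z=U_0-V_0$. Then $U_t-V_t=(1-t)Z+2t\Delta$ and $Z^2=I-4U_0V_0$. Thus $\|Z\|_2\le1+2\sqrt\omega$, and
\[
U_tV_t/t-I=(1-t)^2U_0V_0/t-(1-t)(Z\Delta+\Delta Z)/2-t\Delta^2 .
\]

(b) The commuting matrices $U_t,V_t$ have positive definite sum and product, so both are positive definite. The set $\cM[X^+,\mu^+]$ contains a pair $(I,V')$ in which $V'$ is similar to $X^+S^+/\mu^+$ and hence to $U_tV_t/t$. So $\|V'-I\|=\beta_t$, and (\ref{minty}) gives the last claim.

(c) By (\ref{minty}), $\|Z-2\Delta\|\le\sqrt\nu$. Therefore $\omega\le(\sqrt\nu+\|Z\|^2)/4\le\nu$.

Now repeat the step with $t=1$. By (a) and (b), the iterates $X^j$ satisfy $\delta(X^j,\mu)\le\delta^{2^j}$, and so $X^j\preceq X/(1-\delta)$. They converge to $X_\mu$, and
\[
\|X^{-1/2}X_\mu X^{-1/2}-I\|\le\sum_{j\ge0}\delta^{2^j}/(1-\delta)\le2\delta .
\]
Thus $F:=(X^{-1/2}X_\mu X^{-1/2})^{1/2}$ satisfies $\|F^{\pm1}-I\|\le2\delta$.

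Let $(\bar U,\bar V)$ be the element of $\cM[X_\mu,\mu]$ with sum $I$. After an orthogonal conjugation of this pair, $(F\bar UF,F^{-1}\bar VF^{-1})\in\cM[X,\mu]$. Since $\bar\omega(\mu)\le1$, we have $\|\bar U\|_2,\|\bar V\|_2\le2$, so the two components differ from $\bar U$ and $\bar V$ by at most $9\delta$ each. Then (\ref{minty}) gives $\|U_0-\bar U\|\le27\delta$, and
\[
\omega=\|U_0-U_0^2\|\le\bar\omega(\mu)+27\delta(5+27\delta)\le\bar\omega(\mu)+200\delta.\qedhere
\]
\end{proof}

We next describe a version of the usual artificial variable construction. Let $(W,-W)$ be the element of $\cM$ with sum zero. For $(X,\theta,S)\in\E\times\R\times\E$ put
\begin{gather*}
X^\circ:=X-\theta(I-W),\qquad S^\circ:=S-\theta(I+W),\\
\zeta:=1-\ip{I+W}{X-I}-\ip{I-W}{S-I}+(\nu-\|W\|^2)(\theta-1).
\end{gather*}
Let $\cM^\sharp$ be the set of all $((X,\theta),(S,\zeta))$ with $(X^\circ,S^\circ)\in\cM$. The differences between any two triples satisfy
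\begin{equation}\label{diff}
\ip{\Delta X}{\Delta S}+\Delta\theta\,\Delta\zeta=\ip{\Delta X^\circ}{\Delta S^\circ}.
\end{equation}
Hence $\cM^\sharp$ is monotone over $\E\times\R$. It contains the pair of identity matrices of order $\nu+1$.

Let $(X^*,S^*)\in\E\times\E$ be any pair, not necessarily in $\cM$, and let $H$ be its trace. Applying (\ref{diff}) with the triple $(X^*,0,S^*)$ gives
\begin{gather}
\ip X{S^*}+\ip{X^*}S+\theta\zeta^*=\ip XS+\theta\zeta+\ip{X^*}{S^*}-\ip{X^\circ-X^*}{S^\circ-S^*},\label{id}\\
\zeta^*:=1+\nu-H+\|W\|^2-\ip W{X^*-S^*}.\notag
\end{gather}
If $X^*,S^*\succeq0$, then $\|X^*\pm S^*\|\le H$, and therefore
\begin{equation}\label{zeta}
\zeta^*\ge-H(1+\|W\|),\qquad \zeta^*\ge3/4\ \text{ if }H\le1,\qquad\|W\|\le H\ \text{ if }(X^*,S^*)\in\cM .
\end{equation}
The last inequality follows from (\ref{minty}).

\begin{prop}\label{prop:embed}
Suppose that (\ref{SC}) holds, and let $\cM=R^{-1}\cM_0$.\\[3pt]
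(a) For $\mu\le1$, the central pair of $\cM^\sharp$ has trace at most $2(\nu+1)$. On the blocks of $\E_1$ and on the artificial block, its sum has all eigenvalues at least $1/(2(\nu+1)\kappa)$.\\[3pt]
(b) If a positive element of $\cM^\sharp$ has gap $g\le\eps/(3\nu)$, then $R(X^\circ,S^\circ)$ is an $\eps$-solution.
\end{prop}

\begin{proof}
Let $(X^*,S^*)=R^{-1}(\bar X,\bar S)$. By (\ref{zeta}), $\zeta^*\ge3/4$ and $\|W\|\le1$. The pair $((X^*,0),(S^*,\zeta^*))$ lies in $\cM^\sharp$ and has gap zero. Applying (\ref{cross}) and (\ref{dom}) to it gives the eigenvalue bound. Applying (\ref{cross}) to the identity pair gives the trace bound.

In (b), (\ref{id}) gives $\theta\le4g/3$. Since $0\preceq I\pm W\preceq2I$, we get $X^\circ,S^\circ\succeq-3gI$ and $\ip{X^\circ}{S^\circ}\le g+\nu\theta^2\le3g$.
\end{proof}

\section{Global superlinear convergence under strict complementarity}

In this section $\cM$ is a monotone set that contains $(I,I)$, and $\eps\in(0,1]$. Define
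\[
\kappa(\eps):=\max\{1,\ 1/\lambda_{\min}(X_\eps+S_\eps)\}.
\]

\subsection{The curvature of the central path}

We first show that a subspace moved by a one-parameter scaling group is almost invariant under the group, except near a few times.

\begin{lemma}\label{lem:crit}
Let $\cD$ be a self-adjoint operator on a Euclidean space with eigenvalues in $\{0,1,2\}$. Let $\cL$ be a subspace of dimension $N$, and let $\Pi_\tau$ be the orthogonal projector onto $e^{\tau\cD}\cL$. There is a set $\cT_0\subset\R$ of at most $2N$ points such that
\[
\|(I-\Pi_\tau)\cD\Pi_\tau\|\le2e^{-d}\qquad\text{whenever }\dist(\tau,\cT_0)\ge d\ge1 .
\]
\end{lemma}

\begin{proof}
Work in an orthonormal eigenbasis of $\cD$, and let the columns of $B$ be a basis of $\cL$. By the Cauchy-Binet formula,
\[
\psi(\tau):=\tfrac12\ln\det(B^Te^{2\tau\cD}B)=\tfrac12\ln\sum_{j=0}^{2N}a_je^{2j\tau},\qquad a_j\ge0 .
\]
We have $\psi'=\tr(\Pi_\tau\cD)$ and $\Pi_\tau'=(I-\Pi_\tau)\cD\Pi_\tau+\Pi_\tau\cD(I-\Pi_\tau)$. Hence $\psi''/2=\|(I-\Pi_\tau)\cD\Pi_\tau\|^2$. By the second expression for $\psi$, this is the variance of $j$ under probabilities proportional to $a_je^{2j\tau}$.

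Let $\cT_0$ be the set of breakpoints of the convex function $\max_j(\ln a_j+2j\tau)$. A single index $j_0$ attains the maximum throughout $[\tau-d,\tau+d]$. Comparison at the two endpoints shows that the probability of $j$ at $\tau$ is at most $e^{-2|j-j_0|d}$. The variance is therefore at most $2\sum_{i\ge1}i^2e^{-2id}\le4e^{-2d}$.
\end{proof}

\begin{prop}\label{prop:curv}
Let $K=6\nu\kappa(\eps)$ and $\tau_\eps=\frac12\ln(1/\eps)$. There is a set $\cT\subset[0,\tau_\eps]$ of at most $2N+2$ points, including $0$ and $\tau_\eps$, such that
\[
\bar\omega(e^{-2\tau})=O(K^8e^{-d})\qquad\text{for all }\tau\in[0,\tau_\eps]\text{ with }d:=\dist(\tau,\cT)\ge1 .
\]
\end{prop}

\begin{proof}
After an orthogonal change of basis in each block, $X_\eps$ and $S_\eps$ are diagonal. Let $\alpha=\{i\mid(X_\eps)_{ii}\ge(S_\eps)_{ii}\}$, and let $\gamma$ be its complement. The diagonal entries of $X_\eps$ on $\alpha$, and those of $S_\eps$ on $\gamma$, are at least $1/(2\kappa(\eps))$.

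For $\mu=e^{-2\tau}$, let $G$ be diagonal with entries $1$ on $\alpha$ and $\mu^{-1/2}$ on $\gamma$. Define
\[
\Phi(U,V):=(GUG,\ G^{-1}VG^{-1}/\mu).
\]
Then $\Phi=e^{\tau\cD}$, where $\cD$ multiplies the $\alpha\alpha$, off-diagonal and $\gamma\gamma$ blocks of $U$ by $0,1,2$, and those of $V$ by $2,1,0$. Apply Lemma \ref{lem:crit} to the direction space $\cL$ of $\cM$, and let $\cT=(\cT_0\cap[0,\tau_\eps])\cup\{0,\tau_\eps\}$. Fix $\tau$ as in the statement and write $\Pi=\Pi_\tau$. For $z\in\E\times\E$, let $z_0,z_1,z_2$ be its components in the eigenspaces of $\cD$.

Put $z=(\widehat X,\widehat S):=\Phi(X_\mu,S_\mu)$ and $z^*:=\Phi(X_\eps,S_\eps)$. By (\ref{cross}),
\[
\tr(X_\mu+S_\mu)\le2\nu,\qquad\ip{X_\mu}{S_\eps}+\ip{X_\eps}{S_\mu}\le2\nu\mu .
\]
Hence $\tr(\widehat X+\widehat S)\le2\nu+4\nu\kappa(\eps)\le K$. Since $\widehat X\widehat S=I$, all eigenvalues of $\widehat X$ and $\widehat S$ lie in $[1/K,K]$. From $X_\eps S_\eps=\eps I$ we also get
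\[
\|z^*\|\le K,\qquad z_1^*=0,\qquad\|z_2^*\|\le K\eps/\mu\le Ke^{-d}.
\]

The vector $v:=z-z^*$ lies in $\Phi\cL$ and has norm at most $2K$. Lemma \ref{lem:crit} gives $\|(I-\Pi)\cD v\|\le4Ke^{-d}$. Splitting $\cD v$ into its projection and the remainder then gives $\|(I-\Pi)\cD^2v\|\le16Ke^{-d}$. Since $v_1=2\cD v-\cD^2v$ and $v_2=(\cD^2v-\cD v)/2$,
\begin{equation}\label{comp}
\|(I-\Pi)v_i\|\le24Ke^{-d},\qquad i=1,2 .
\end{equation}

We now show that $v_1=z_1$ itself is small. The quadratic form $Q(U,V)=\ip UV$ is nonnegative on $\Phi\cL$. Therefore
\[
Q(z_1)\ge Q(z_1)-Q(\Pi z_1)\ge-\|z_1\|\,\|(I-\Pi)z_1\| .
\]
On the other hand, $\widehat X\widehat S=I$ gives $\widehat S_{\alpha\gamma}=-\widehat X_{\alpha\alpha}^{-1}\widehat X_{\alpha\gamma}\widehat S_{\gamma\gamma}$, and so
\[
Q(z_1)=-2\tr\big(\widehat X_{\alpha\gamma}^T\widehat X_{\alpha\alpha}^{-1}\widehat X_{\alpha\gamma}\widehat S_{\gamma\gamma}\big)\le-2\|\widehat X_{\alpha\gamma}\|^2/K^2 .
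\]
The same bound holds with $\widehat S_{\alpha\gamma}$ in place of $\widehat X_{\alpha\gamma}$. Averaging gives $Q(z_1)\le-\|z_1\|^2/(2K^2)$. With (\ref{comp}) we conclude that $\|z_1\|\le48K^3e^{-d}$.

Consider the element
\[
z-\Pi v_2=z_0+z_1+z_2^*+(I-\Pi)v_2
\]
of $\Phi\cM$. It lies within $O(K^3e^{-d})$ of $z_0$, and hence of $(\Theta\widehat X,\widehat S(I-\Theta))$, where $\Theta$ is the coordinate projector onto $\alpha$. Apply the map $(U,V)\mapsto(\widehat X^{-1/2}U\widehat X^{-1/2},\widehat X^{1/2}V\widehat X^{1/2})$. It takes $\Phi\cM$ to an orthogonal conjugate of $\cM[X_\mu,\mu]$. It takes the element above to within $O(K^4e^{-d})$ of
\[
(\widetilde\Theta,\ I-\widetilde\Theta),\qquad\widetilde\Theta:=\widehat X^{-1/2}\Theta\widehat X^{1/2}.
\]
By (\ref{minty}), the element $(U_0,V_0)$ of this set with sum $I$ satisfies $\|U_0-\widetilde\Theta\|=O(K^4e^{-d})$. Finally, $\widetilde\Theta^2=\widetilde\Theta$ and $\|\widetilde\Theta\|_2\le K$, so $\bar\omega(\mu)=\|U_0-U_0^2\|=O(K^8e^{-d})$.
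\end{proof}

\subsection{The number of Newton steps}

The following method uses neither $\kappa(\eps)$ nor $\cT$.

\medskip
\noindent{\bf Algorithm 1} (with target $\eps$). Start from $X=S=I$ and $\mu=1$. While $\mu>\eps$, repeat:
\begin{enumerate}
\item Let $\chi=\max\{\delta(X,\mu),\omega(X,\mu)\}$. If $\chi>2^{-8}$, put $t=1-1/\lceil4\sqrt\nu\rceil$. Otherwise let $t$ be the first term of $2^{-4},2^{-8},2^{-16},\dots$ for which $t^4<\chi$ or $t\le\eps/\mu$.
\item Take one Newton step with parameter $\max\{t,\eps/\mu\}$, followed by four with parameter $1$.
\end{enumerate}

\begin{theorem}\label{thm:core}
Algorithm 1 returns a positive pair $(X,S)\in\cM$ such that the eigenvalues of $XS$ lie in $[\eps/2,2\eps]$. It solves $O(1+\sqrt\nu\log(1/\eps))$ linear systems. This number is also
\[
O\big(N\sqrt\nu\,\log(2\nu\kappa(\eps))+N\log(2+\log(1/\eps))\big).
\]
\end{theorem}

\begin{proof}
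Put $\bar t=\min\{t,1/16\}$. We claim that each iteration ends with $\delta\le\bar t^{\,12}$. By induction it starts with $\delta\le1/32$. If $\chi>2^{-8}$, Lemma \ref{lem:newton} bounds $\beta$ in the first Newton step by $1/12+3\delta/4+\delta^2\le1/8$. Otherwise $\chi\le t^2$ by the choice of $t$, and $\beta\le t+(1+2t)t^2+t^4\le2t$. In both cases the four remaining steps reduce $\beta$ to at most $(2\bar t\,)^{16}\le\bar t^{\,12}$. This proves the claim and the assertion about the output.

Let $\tau_k=\frac12\ln(1/\mu_k)$ at the start of iteration $k$, and let $\ell_k=\tau_{k+1}-\tau_k$. We ignore the last iteration. All others have $\ell_k=\frac12\ln(1/t_k)\ge1/(10\sqrt\nu)$, which gives the first bound.

Let $d_k=\dist(\tau_k,\cT)$. By Proposition \ref{prop:curv} there is $d^*=O(\log K)$, with $d^*\ge12$, such that $d_k\ge d^*$ implies $\bar\omega(\mu_k)\le\frac12e^{-d_k/2}$. There are $O(N\sqrt\nu\,d^*)$ iterations with $d_k<d^*$. For the others, Lemma \ref{lem:newton}(c) gives
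\[
\chi_k\le\tfrac12e^{-d_k/2}+200\,\bar t_{k-1}^{\,12}\le\max\{e^{-d_k/2},\ \bar t_{k-1}^{\,8}\}\le2^{-8}.
\]
Thus $t_k^4<\chi_k$, and
\begin{equation}\label{step}
\ell_k\ge\min\big\{d_k/16,\ \max\{1,2\ell_{k-1}\}\big\}.
\end{equation}

Fix two consecutive points $a<a'$ of $\cT$. The iterations with $\tau_k\in[a+d^*,a'-d^*]$ are consecutive; number them $i=0,1,\dots$. We claim that the $i$-th one has $\ell_k\ge\min\{d_k/16,2^i\}$. This follows from (\ref{step}) by induction, because $\ell_{k-1}\ge d_{k-1}/16$ implies $d_k\le17\ell_{k-1}$ and hence $2\ell_{k-1}\ge d_k/16$.

Since $d_k\le\tau_\eps$, we have $\ell_k\ge d_k/16$ after the first $O(\log(2+\tau_\eps))$ of these iterations. Each later one multiplies $\tau-a$ by at least $17/16$, or multiplies $a'-\tau$ by at most $15/16$. So the interval contains $O(\log(2+\tau_\eps))$ iterations. There are at most $2N+1$ intervals.
\end{proof}

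Theorem \ref{thm:core} applies to every instance. Strict complementarity serves to bound $\kappa(\eps)$ uniformly in $\eps$.

\begin{theorem}\label{thm:sc}
Suppose that (\ref{SC}) holds with $q=0$. Then Algorithm 1, applied to $(R^{-1}\cM_0)^\sharp$ with target $\eps/(12\nu^2)$, yields an $\eps$-solution of (\ref{P}) after solving
\[
O\big(N\sqrt\nu\,\log(2\nu\kappa)+NL\big)
\]
linear systems.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:embed}(a), $\kappa(\mu)\le2(\nu+1)\kappa$ for all $\mu\le1$. The output has gap at most $\eps/(3\nu)$. Apply Theorem \ref{thm:core} and Proposition \ref{prop:embed}(b).
\end{proof}

The next example shows that $\kappa$ does not control the error bound modulus. Theorem \ref{thm:sc} therefore cannot be obtained by estimating that modulus in a local theorem.

\begin{example}\label{ex}
Let $k\ge1$ and $x_0=1/2$. Minimize $x_1+\dots+x_k+w_1+w_2$ subject to
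\[
\begin{pmatrix}1&x_{j-1}\\x_{j-1}&x_j\end{pmatrix}\succeq0\ \ (1\le j\le k),\qquad
\begin{pmatrix}z&x_k\\x_k&w_1\end{pmatrix}\succeq0,\qquad
\begin{pmatrix}2-z&x_k\\x_k&w_2\end{pmatrix}\succeq0 .
\]
The solution is $x_j=2^{-2^j}$, $z=1$ and $w_1=w_2=\varrho:=2^{-2^{k+1}}$. Each dual block has rank one. The $(2,2)$ entries of the dual blocks are $1$ in the last two blocks, $\lambda_k=1+4x_k$, and $\lambda_j=1+2\lambda_{j+1}x_j$ for $j<k$. They all lie in $[1,2]$. Hence $\bar X+\bar S\succeq I$, and (\ref{SC}) holds with $R=\kappa=O(k)$.

Fixing $z$ raises the optimal value by only $\varrho\,(1/z+1/(2-z)-2)$, so the second order growth constant is $O(\varrho)$. Start the exact ALM with penalties $c_j$ at the best feasible point with $z=1/2$. Its primal iterates are proximal point iterates \cite{Roc}, so $\sum_j\|X^{j+1}-X^j\|^2/(2c_j)\le\varrho$. By the Cauchy-Schwarz inequality, $z$ stays below $3/4$ as long as $\sum_jc_j<1/(32\varrho)$. In contrast, Theorem \ref{thm:sc} reaches accuracy $\varrho^2$ in $O(k^2)$ Newton steps.
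\end{example}

\section{Doubly logarithmic complexity under partial strict complementarity}

We now let $q\ge1$ and impose nothing on the scalar blocks. The central path may then have exponentially many bends, as it does in linear programming \cite{ABGJ}, so we do not follow it.

\begin{theorem}\label{thm:main}
Suppose that (\ref{SC}) holds with $q\ge1$, and that $R$ and $\kappa$ are given. Then an $\eps$-solution of (\ref{P}) can be computed deterministically by solving at most
\[
N\sqrt\nu\,\log(2\nu\kappa)\,L^{O(\log2q)}
\]
linear systems. The number of arithmetic operations has the same bound, multiplied by a polynomial in $N+m$.
\end{theorem}

We write elements of $\E_1\times\R^q$ as $\bX=(X,x)$ and $\bS=(S,s)$. Products and quotients of vectors are componentwise. The proof reduces the theorem to the following situation.

\begin{assumption}\label{ass}
The space $\E_1$ is nonzero, and the monotone set $\cM$ contains a positive pair $(\bX^*,\bS^*)$ with
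\[
\bX^*\bS^*=\eps I,\qquad\tr(\bX^*+\bS^*)\le1,\qquad X^*+S^*\succeq I/\kappa .
\]
The numbers $\eps=4^{-J}$, with $J$ an integer, and $\kappa\ge1$ are known. We put $\Gamma=100\nu\kappa$.
\end{assumption}

We call $(\bX^*,\bS^*)$ the \emph{reference pair}; it is not known. Our aim is to find any positive pair in $\cM$ with gap at most $2\nu\eps$. For a vector $u>0$ of penalty parameters, define
\[
y^+:=x^*/u,\qquad y^-:=s^*u,\qquad h:=\max_i\max\{y_i^+,y_i^-\}\ge\sqrt\eps .
\]
The next two lemmas find, for each $i$, a sign that is correct whenever $y_i^+$ or $y_i^-$ is close to $h$. The first one rescales the semidefinite part so that it does not dominate the scalar part.

\begin{lemma}\label{lem:scale}
Under Assumption \ref{ass}, for any $u>0$ one can compute $X\succ0$ and $\mu\in\{1,4^{-1},\dots,4^{-J}\}$ with the following property. The image of the reference pair in $\cM[(X,\sqrt\mu\,u),\mu]$ has scalar parts $y^\pm/\sqrt\mu$ and trace at most $\Gamma h/\sqrt\mu$. The cost is $O(N\sqrt\nu\,\log\Gamma\,\log^2(J+2))$ linear systems.
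\end{lemma}

\begin{proof}
Replace the inequalities by quadratic penalties, that is, consider
\[
\cM_u:=\{(X,S)\mid((X,u\xi),(S,-\xi/u))\in\cM\text{ for some }\xi\in\R^q\}.
\]
Differences of its elements satisfy $\ip{\Delta X}{\Delta S}\ge\|\Delta\xi\|^2$, so $(X,S)$ determines $\xi$. Every $P\in\E_1$ is the sum of an element of $\cM_u$, because $\cM[(I,u),1]$ has an element with sum $(P,0)$. Thus $\cM_u$ is monotone over $\E_1$. Comparison with the reference pair shows that its elements satisfy
\[
\ip{X-X^*}{S-S^*}\ge\|\xi\|^2-\ip\xi{y^+-y^-}-q\eps .
\]

Let $\mu\in[\eps,1]$. Take a positive element of $\cM_u^\sharp$ with gap at most $2\nu\mu$, and let $\xi$ correspond to $(X^\circ,S^\circ)$. By (\ref{id}) and (\ref{zeta}),
\begin{equation}\label{pen}
\ip X{S^*}+\ip{X^*}S+\tfrac34\theta+\|\xi\|^2\le3\nu\mu+\sqrt q\,h\|\xi\| .
\end{equation}
The matrices in $\cM_u^\sharp$ have order at most $\nu$. So (\ref{pen}) applies both to the central pair at $\mu$ and to the output of Algorithm 1 with target $\mu$.

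Suppose that $h\le\sqrt\mu$. Then (\ref{pen}) gives
\[
\ip X{S^*}+\ip{X^*}S+\tfrac34\theta+\tfrac12\|\xi\|^2\le4\nu\mu .
\]
Hence $\|\xi\|^2\le8\nu\mu$. By (\ref{dom}), the set $\cM_u^\sharp$ also has $\kappa(\mu)\le6\nu\kappa\le\Gamma$.

To test $j\in\{0,\dots,J\}$, run Algorithm 1 on $\cM_u^\sharp$ with target $\mu=4^{-j}$. Allow it the number of steps that Theorem \ref{thm:core} gives when $\kappa(\mu)\le\Gamma$. Accept $j$ if the algorithm finishes and its output has $\|\xi\|^2\le8\nu\mu$. We have shown that rejection of $j$ implies $h>2^{-j}$.

If $0$ is rejected, take $X=I$ and $\mu=1$. The trace is then at most $1+2qh\le\Gamma h$. Otherwise bisection finds an accepted $j$ such that $j=J$ or $j+1$ is rejected; this does not require the test to be monotone in $j$. In either case $h\ge\sqrt\mu/2$. Take $X$ from the accepted output. Since $\mu X^{-1}\preceq2S$, (\ref{pen}) bounds the trace by
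\[
\frac{2\ip{X^*}S+\ip X{S^*}}\mu+\frac{2qh}{\sqrt\mu}\le6\nu+\frac{8\nu h}{\sqrt\mu}\le\frac{\Gamma h}{\sqrt\mu}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:local}
Let $\Gamma\ge100\nu$. Let a monotone set $\cM'$ contain a positive pair $(\bX^*,\bS^*)$ with $\bX^*\bS^*=\eps'I$, where $\eps'$ is known and the trace $H$ is unknown. With $O(\sqrt\nu\log\Gamma)$ linear systems one can compute one of the following:\\[3pt]
(i) a positive pair in $\cM'$ with gap at most $2\nu\eps'$;\\[3pt]
(ii) a vector $\sigma\in\{+,-\}^q$ such that $\sigma_i=+$ if $x_i^*\ge H/\Gamma^2$, and $\sigma_i=-$ if $s_i^*\ge H/\Gamma^2$.
\end{lemma}

\begin{proof}
Let $(W,-W)\in\cM'$, $\Lambda=\Gamma^4$ and $\eta=\max\{\|W\|,\Lambda\sqrt{\eps'}\}$. The statement is invariant under multiplication of $\cM'$ by a positive scalar. Multiplying by a power of two, we may assume that $\Lambda^{-2}/2<\eta\le\Lambda^{-2}$.

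Run Algorithm 1 on $(\cM')^\sharp$ with the two targets $\mu_1=\eta^2/\Lambda^2$ and $\mu_2=\Lambda^{-2}$. Both lie in $[\Lambda^{-6}/4,1]$, which gives the cost, and both are at least $\eps'$. Each output has gap at most $4\nu\mu$. By (\ref{id}),
\begin{equation}\label{loc}
\ip{\bX}{\bS^*}+\ip{\bX^*}{\bS}+\theta\zeta^*\le5\nu\mu .
\end{equation}
In particular, $\theta\le7\nu\mu$ if $H\le1$.

Suppose first that $H\le\Lambda\sqrt{\eps'}$. Since $\|W\|\le H$, we have $\mu_1=\eps'$ and $H\le1$. Take $\mu=\mu_1$. Then $\bX^*,\bS^*\succeq(\eps'/H)I\succeq(\sqrt\mu/\Lambda)I$, so (\ref{loc}) gives $\bX,\bS\preceq5\nu\Lambda\sqrt\mu\,I$. The eigenvalues of $\bX\bS$ are at least $\mu/2$, and $\sqrt\mu\le\Lambda^{-3}$. Therefore
\[
\bX,\bS\succeq\frac{\sqrt\mu}{10\nu\Lambda}I\succ14\nu\mu I\succeq2\theta I .
\]
It follows that $0\prec\bX^\circ\preceq\bX$ and $0\prec\bS^\circ\preceq\bS$, so $(\bX^\circ,\bS^\circ)$ satisfies (i).

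The algorithm tests whether the pair $(\bX^\circ,\bS^\circ)$ at $\mu_1$ satisfies (i). If it does not, then $H>\Lambda\sqrt{\eps'}$, and so $H\ge\eta=\Lambda\sqrt{\mu_1}$. We claim that the signs of $x_i-s_i$ satisfy (ii) whenever
\begin{equation}\label{test}
\sqrt\mu\le H/\Lambda,\qquad\theta\le\sqrt\mu/(8\Gamma^2).
\end{equation}
Indeed, $\zeta^*\ge-2H$. If $x_i^*\ge H/\Gamma^2$, then (\ref{loc}) gives $s_i\le\Gamma^2(5\nu\mu/H+2\theta)\le\sqrt\mu/2$. Since $x_is_i\ge\mu/2$, we get $x_i>s_i$. The other sign is symmetric.

At $\mu_1$ the first condition in (\ref{test}) holds, and the second can be tested. If the second fails, then $\theta>7\nu\mu_1$, which forces $H>1$. Then the first condition holds at $\mu_2$.

It remains to check the second condition at $\mu_2$. By (\ref{cross}), $\tr(\bX+\bS)\le\nu+1+4\nu\mu_2\le6\nu$. Apply (\ref{id}) with $(W,-W)$ in place of $(X^*,S^*)$; for this pair $\zeta^*=1+\nu-\|W\|^2\ge\nu$. We obtain
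\[
\theta\le4\mu_2+6\|W\|\le10\Lambda^{-2}\le\sqrt{\mu_2}/(8\Gamma^2).\qedhere
\]
\end{proof}

These signs tell us how to change $u$ by a constant factor. To make larger changes we use a combinatorial lemma. Let $a$ be an unknown real vector indexed by $\{1,\dots,q\}\times\{+,-\}$. The \emph{height} of $(i,\pm)$ at $p\in\R^q$ is $a_{i,\pm}\mp p_i$. Let $T(p,D)$ be the set of indices whose height at $p$ is within $D$ of the largest height. Then
\begin{equation}\label{move}
T(p',D)\subseteq T(p,\ D+2\|p-p'\|_\infty).
\end{equation}
We identify a sign vector $\sigma$ with the set $\{(i,\sigma_i)\}$, and call it \emph{$D$-correct at $p$} if $T(p,D)\subseteq\sigma$.

The recursion below makes one call at full strength among several calls at reduced strength. This pattern is due to Parys \cite{Parys} for parity games. We also recall a reweighting of this type from recent quasi-polynomial algorithms for mean-payoff games, and claim no priority for that device.

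\begin{lemma}\label{lem:game}
Given an oracle that returns a $1$-correct sign vector at any point, one can compute a $2^k$-correct sign vector at $0$ with $(k+2)^{O(\log2q)}$ queries and operations. All query points have $\|p\|_\infty=O(2^k)$.
\end{lemma}

\begin{proof}
We construct two procedures with arguments $(p,D,w)$, where $D$ is a power of two and $w$ assigns nonnegative weights to the indices. Write $w(T)$ for the total weight of a set $T$. Each procedure always returns a sign vector, and this vector is $D$-correct at $p$ if the following promise holds.
\begin{itemize}
\item {\sc Sign} has $c=132$. Its promise is $w(T(p,cD))\le1$.
\item {\sc Merge} has $c=32$ and depends on two fixed sign vectors $\rho,\rho'$. Its weights vanish on the coordinates where $\rho_i=\rho_i'$. Its promise is that $w(T(p,cD))\le1$, and that $T(p,cD)\subseteq\rho$ or $T(p,cD)\subseteq\rho'$.
\end{itemize}
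In {\sc Sign} all coordinates are called \emph{open}. In {\sc Merge} the open coordinates are those with $\rho_i\ne\rho_i'$. The \emph{initial weights} equal $1/(2q)$ on both indices of every open coordinate, so their total is at most $1$.

\smallskip
\emph{The procedures.} If $D\le1$, query the oracle. Otherwise suppose that $w_{i,+}w_{i,-}>1$ for every open $i$. Then each open coordinate has an index of weight greater than $1$, which the promise excludes from $T(p,D)$. Return the opposite sign there, and $\rho_i$ on the other coordinates.

In the remaining case put $d=D/1024$. A \emph{walk} of length $\ell$ with weights $w'$ consists of $\ell/d$ steps $p'\leftarrow p'+d\sigma$, where $\sigma$ is the output of the same procedure at $(p',2d,w')$. Its \emph{direction} is the sign vector of its total displacement, with ties broken arbitrarily.
\begin{enumerate}
\item Make the preliminary walks from $p$. In {\sc Sign} there is one, of length $33D$, with weights $8w/7$. In {\sc Merge} there are two in succession. The first has length $2D$ and uses $w$ multiplied by $8/7$ on $\rho$. The second has length $6D$ and uses $w$ multiplied by $8/7$ on $\rho'$. Let $\bar p$ be the point reached.
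\item Let $\bar\sigma$ be the output of the same procedure at $(\bar p,D/2,w)$. Put $\bar w=w/2$ on $\bar\sigma$ and $\bar w=4w$ elsewhere.
\item Make a final walk from $p$ with weights $\bar w$. Its length is $33D$ in {\sc Sign} and $2D$ in {\sc Merge}.
\item {\sc Merge} returns the coordinatewise majority of its three directions. {\sc Sign} takes its two directions as $\rho,\rho'$, and returns the output of {\sc Merge} at $(p,D)$ with the initial weights.
\end{enumerate}

\emph{Correctness.} We use induction on $D$, first for {\sc Merge} and then for {\sc Sign}. Assume the promise, and put $T^*=T(p,cD)$. All points of the walks lie within $cD/4$ of $p$. By (\ref{move}), the set in the promise of every call in steps 1--3 is contained in $T^*$. In particular, $\bar\sigma$ is $D/2$-correct at $\bar p$.

Call a step \emph{good} if its sign vector is $2d$-correct, and a walk good if all its steps are. A good step lowers the largest height by exactly $d$, and lowers no height by more. A good walk of length $\ell$ therefore strictly lowers every height that started less than $\ell$ below the largest. So its direction is $D'$-correct at its starting point for all $D'<\ell$.

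We claim that either all preliminary walks are good or the final walk is good. Let $F(p')$ be the least $r\ge0$ with $w(T(p',r))>7/8$, or $\infty$ if there is none. Any step increases $F$ by at most $2d$, and a good step does not increase it. A preliminary step from a point with $F>2cd$ is good, because its weights are at most $8w/7$ and so its promise holds. Suppose that some preliminary step is not good, and consider the last such step. It shows that
\[
F(\bar p)\le(2c+2)d\le D/2 .
\]
Hence $w(T^*\cap\bar\sigma)>7/8$, so $w(T^*\setminus\bar\sigma)<1/8$ and $\bar w(T^*)\le1$. Every call in the final walk then satisfies its promise, which proves the claim.

In {\sc Merge}, the direction of any good walk is $D$-correct at $p$. For the second walk this follows from (\ref{move}), since its direction is $5D$-correct at a point within $2D$ of $p$. If $T^*\subseteq\rho$, the weights of the second walk agree with $w$ on $T^*$, so that walk is good. If $T^*\subseteq\rho'$, the first walk is good for the same reason. In either case the claim supplies another good walk, so the majority is $D$-correct. In {\sc Sign}, the claim shows that one of the two directions is $32D$-correct at $p$. This is the promise needed by {\sc Merge}.

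\smallskip
\emph{Cost.} The product $w_{i,+}w_{i,-}$ is the same for all open $i$. It starts at $1/(4q^2)$, is unchanged in step 2, and grows by a factor of at least $8/7$ in each call from a walk. A chain of nested calls of one procedure thus has length at most $k$ and contains $O(\log2q)$ calls from walks. Each call makes $O(1)$ calls from walks and one call in step 2. The recursion tree therefore has $(k+2)^{O(\log2q)}$ nodes. Attaching a {\sc Merge} tree to each {\sc Sign} node preserves this form.

Finally, call {\sc Sign} at $(0,2^k)$ with the initial weights. The displacements along a chain are bounded by a geometric series, which gives the bound on the query points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First suppose that Assumption \ref{ass} holds. Let $a_{i,+}=\log_2x_i^*$ and $a_{i,-}=\log_2s_i^*$. Run the algorithm of Lemma \ref{lem:game} with the least $k$ such that $2^k\ge2J$.

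To answer a query $p$, put $u_i=2^{\lfloor p_i\rfloor}$ and apply Lemma \ref{lem:scale}. Then apply Lemma \ref{lem:local} to the scaled set, with $\eps'=\eps/\mu$. Outcome (i) gives a positive pair in $\cM$ with gap at most $2\nu\eps$, and we stop. In outcome (ii), note that every index in $T(p,1)\subseteq T(\lfloor p\rfloor,3)$ has scaled value at least
\[
h/(8\sqrt\mu)\ge H/(8\Gamma)\ge H/\Gamma^2 .
\]
So $\sigma$ is $1$-correct at $p$.

If outcome (i) never occurred, we would obtain a $2^k$-correct sign vector at $0$. But all $x_i^*$ and $s_i^*$ lie in $[\eps,1]$. Hence $T(0,2^k)$ contains both signs of every coordinate, and no such vector exists. So outcome (i) occurs, after at most $N\sqrt\nu\,\log\Gamma\,(k+2)^{O(\log2q)}$ linear systems.

All the powers of two that we use have exponents of size $O(J+\log\Gamma)$. They, and the integer parts $\lfloor p_i\rfloor$, are found by repeated squaring and bisection. This fits within the stated operation count.

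Now suppose that (\ref{SC}) holds. Take $\cM=(2(\nu+1))^{-1}(R^{-1}\cM_0)^\sharp$, and count the artificial block in $\E_1$. By Proposition \ref{prop:embed}(a), Assumption \ref{ass} holds with $4(\nu+1)^2\kappa$ in place of $\kappa$, for every $J$ with $4^{-J}\le1/(4(\nu+1)^2)$. Choose the least $J$ with $8(\nu+1)^34^{-J}\le\eps/(3\nu)$. Then $k=O(L)$. After undoing the scaling, the computed pair has gap at most $\eps/(3\nu)$, and Proposition \ref{prop:embed}(b) completes the proof.
\end{proof}

\subsection{On the exact comparison of optimal values}

PosSLP is the problem of deciding whether an integer, given by a circuit with gates $+,-,\times$ and input $1$, is positive. Tarasov and Vyalyi \cite{TV} showed that exact SDP is at least as hard as PosSLP. For problems with a strict complementarity margin we can now prove a converse.

\begin{corollary}\label{cor:exact}
Suppose that the input consists of two instances of (\ref{P}) with integer data, together with integers $R$ and $\kappa$, all in binary, and that both instances satisfy (\ref{SC}). Then their optimal values can be compared exactly with quasi-polynomially many arithmetic operations. If $q=0$ in both instances, polynomially many operations suffice, and this promise problem is polynomial-time Turing equivalent to PosSLP.
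\end{corollary}

\begin{proof}
For an $\eps$-solution, $\ip X{\bar S}$ and $\ip{\bar X}S$ are each at least $-\eps R^2$, and so is their sum. By (\ref{cross}) the sum is at most $\ip XS\le\eps R^2$. Since $f$ is quadratic and $\cA(X-\bar X)=0$,
\[
|f(X)-f(\bar X)|=\tfrac12|\ip{X-\bar X}{S+\bar S}|\le2\eps R^2 .
\]

Let $B$ be the input length. Write $X=YY^T$ and $S=ZZ^T$ in the two KKT systems. The difference of the optimal values is then the only real number that satisfies an existential formula of degree at most $4$ in $B^{O(1)}$ variables. Quantifier elimination \cite[Theorem 14.16]{BPR} gives an equivalent formula in integer polynomials of one variable, with coefficients of $2^{B^{O(1)}}$ bits. This formula defines a single point, so a nonzero one of these polynomials vanishes there. Hence the difference is zero or has absolute value at least $2^{-2^{B^{O(1)}}}$.

It thus suffices to use an $\eps$ with $L=B^{O(1)}$, which repeated squaring produces. Theorems \ref{thm:sc} and \ref{thm:main} give the operation counts. Polynomially many arithmetic operations on binary input can be simulated in polynomial time with a PosSLP oracle \cite{ABKM}.

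For the converse we adapt the idea of \cite{TV} so that the multipliers stay away from zero. Arrange the circuit in layers that each contain $0$ and $1$, with every gate of the form $gg'\pm g''g'''$ in gates of the preceding layer. Represent a gate $g$ of layer $j$ by $a,b\in[0,1]$ with $a-b=c_jg$, where $c_0=1$ and $c_{j+1}=c_j^2/8$. The identity
\[
\Big(\frac{a+a'}2\Big)^2+\Big(\frac{b+b'}2\Big)^2-\Big(\frac{a+b'}2\Big)^2-\Big(\frac{b+a'}2\Big)^2=\frac{(a-b)(a'-b')}2
\]
shows that each new $a$ and $b$ can be taken to be the mean of four such squares.

Introduce a variable $v_i$ for each square, with the constraint $\left(\begin{smallmatrix}1&l_i\\l_i&v_i\end{smallmatrix}\right)\succeq0$. Here $l_i$ is a convex combination of earlier variables and of $0$ and $1$. Let $(a,b)$ represent the output gate, and consider the objectives $\sum_iv_i+a$ and $\sum_iv_i+b$. By monotonicity both are minimized when $v_i=l_i^2$ for all $i$. So the difference of their optimal values has the sign of the output.

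The dual blocks are $\lambda_i(-l_i,1)^T(-l_i,1)$, where $\lambda_i$ equals the objective coefficient of $v_i$ plus $2\sum_{j>i}\lambda_jl_j\,\partial l_j/\partial v_i$. Each $\lambda_i$ is at least $1$ and at most exponential in the number of variables. Thus $\bar X+\bar S\succeq I$, and after clearing denominators (\ref{SC}) holds with $q=0$ and with $R=\kappa$ of polynomial bit length.
\end{proof}

\begin{remark}
The order $\log\log(1/\eps)$ cannot be improved in the arithmetic model. The problem $\max\{x\mid\left(\begin{smallmatrix}1&x\\x&2\end{smallmatrix}\right)\succeq0\}$ is strictly complementary and has value $\sqrt2$. A rational number computed from its data in $k$ operations has height at most $2^{2^{O(k)}}$, so its distance from $\sqrt2$ is at least $2^{-2^{O(k)}}$.
\end{remark}

\section{Concluding discussions}

We have shown that partial strict complementarity gives a global bound on the total number of Newton steps that is polynomial in $\log\log(1/\eps)$. Multiple solutions, degeneracy and small error bound constants do not affect this bound. Apart from the dimensions and the accuracy, only the logarithm of the relative eigenvalue margin enters.

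The results have limits. They count exact arithmetic operations, and they concern the methods constructed here, not the semismooth Newton ALM used in current solvers. The bound for linear inequalities is quasi-polynomial. It is natural to ask whether the ideas behind \cite{OAI}, which we have not used, can make it polynomial. Finally, we do not know whether some method achieves the bound of Theorem \ref{thm:core} with a power of $\log\log\kappa(\eps)$ in place of $\log\kappa(\eps)$. Since $\kappa(\eps)\le\eps^{-1/2}$ always holds, such a method would need no strict complementarity at all.

\end{document}
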